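\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,titlesec,parskip}
\usepackage[hidelinks]{hyperref}

\titleformat{\section}[block]{\large\bfseries\filcenter}{\thesection.}{0.5em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{0.5em}{}[.]
\setlist[enumerate]{label={\rm\textbf{(\roman*)}}}
\numberwithin{equation}{section}

\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
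\newcommand{\rF}{\mathrm{F}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}{\mathsf{u}}
\newcommand{\APS}{\mathrm{AP}^{\mathrm{Schur}}_{p}}

\title{\bfseries Schur approximation does not imply\\ Fourier approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely generated group $\Gamma$ which has the property of completely bounded approximation by Schur multipliers on $S_p$ for every $1<p<\infty$, although $L_p(\LL\Gamma)$ fails the completely bounded approximation property, and even the operator approximation property, for every $p\neq2$. The criterion of Lafforgue and de la Salle therefore has no converse, and Fourier-Schur transference breaks down at the level of approximation properties. We also determine all the possibilities among hyperlinear groups: the exponents for which the two properties hold can be any two nested intervals which are stable under $p\mapsto p'$. Our examples are exact sofic amalgams of two free groups, for which each property is equivalent to the divergence of a prescribed series.
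\end{abstract}

\section*{Introduction}

Approximation properties of noncommutative $L_p$-spaces are invariants of group von Neumann algebras, and Schur multipliers are the standard way of testing them. We begin with the main result, which shows how much this test can miss. Let $\Gamma$ be a countable group. A symbol $m\colon\Gamma\to\CC$ defines a Fourier multiplier $T_m\colon\lambda(g)\mapsto m(g)\lambda(g)$ and a Herz-Schur multiplier $H_m\colon[A_{g,h}]\mapsto[m(g^{-1}h)A_{g,h}]$. Following Lafforgue/de la Salle \cite{LS11}, we say that $\Gamma$ has $\APS$ if there are finitely supported symbols $m_n\to1$ pointwise with
\[
\sup_n\big\|H_{m_n}\colon S_p(\Gamma)\to S_p(\Gamma)\big\|_\cb<\infty.
\]
An operator space $E$ has the CBAP if its identity is a pointwise limit of finite rank maps with uniformly bounded cb-norms, and the CCAP if these can be complete contractions. It has the weaker OAP if some net of finite rank maps $T_\alpha$ satisfies $(\id\otimes T_\alpha)x\to x$ for all $x\in\mathcal K\otimes_{\min}E$. By \cite[Corollary 3.13]{LS11}, for $1<p<\infty$ we have
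\begin{equation}\tag{App$_p$}\label{App}
L_p(\LL\Gamma)\text{ has the CBAP}\ \Longrightarrow\ L_p(\LL\Gamma)\text{ has the OAP}\ \Longrightarrow\ \Gamma\text{ has }\APS.
\end{equation}

\begin{ltheorem}\label{ThmA}
There is a finitely generated exact sofic group $\Gamma$ which has $\APS$ for every $1<p<\infty$, and such that $L_p(\LL\Gamma)$ fails the OAP for every $1<p\neq2<\infty$.
\end{ltheorem}

Thus Schur approximation for all finite exponents does not give the CBAP for a single exponent other than $2$. We now describe the background and two more precise results.

\textbf{A. Transference and approximation.}
Junge/Ruan \cite{JR03} proved that $L_p(\LL\Gamma)$ has the OAP when $\Gamma$ has the approximation property AP of Haagerup/Kraus \cite{HK94}. The negative results for higher rank lattices in \cite{LS11,LS18} go through \eqref{App}. So does the link with the Kakeya problem found by de la Salle \cite{Sa26}. To distinguish von Neumann algebras in this way one needs positive results as well, and it would be very useful to deduce them from Schur estimates. For instance, Lai/Liu \cite{LL26} recently showed that $\mathrm{SL}_3(\ZZ)$ has $\APS$ exactly for $4/3\le p\le4$. They point out that this does not decide the CBAP, which is the subject of the preprint \cite{Pre26}.

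The implications in \eqref{App} could be reversed if $T_m$ and $H_m$ had comparable cb-norms, as they do on amenable groups \cite{NR11,CS15}. González-Pérez, Parcet, Pérez García and Wang \cite{GPPW26} have shown that this fails on free groups and on two rank one algebraic groups, see also Arhancet \cite{Ar26}. Those groups are weakly amenable, so they have all the properties in \eqref{App}. Whether Schur approximation implies the CBAP is recorded as an open problem in the introduction of \cite{GPPW26}, where it motivates the study of biinvariant symbols. Theorem \ref{ThmA} solves it in the negative.

\textbf{B. The two ranges of exponents.}
Consider the sets
\[
\mathsf F(\Gamma)=\{1<p<\infty: L_p(\LL\Gamma)\text{ has the CBAP}\},\qquad
\mathsf S(\Gamma)=\{1<p<\infty:\Gamma\text{ has }\APS\}.
\]
Call an interval in $(1,\infty)$ \emph{symmetric} if it contains $2$ and is stable under $p\mapsto p'$. It may be open, closed or reduced to $\{2\}$. If $\Gamma$ is hyperlinear, then $\mathsf F(\Gamma)\subset\mathsf S(\Gamma)$ are symmetric intervals, see Remark \ref{RemNec}. There are no other restrictions.

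\begin{ltheorem}\label{ThmB}
Given symmetric intervals $I\subset J$, there is a finitely generated exact sofic group $\Gamma$ without the AP such that $\mathsf F(\Gamma)=I$ and $\mathsf S(\Gamma)=J$.
\end{ltheorem}

In particular, the von Neumann algebra invariant $\sup\mathsf F(\Gamma)$ takes every value in $[2,\infty]$. The case $I=(1,\infty)$ shows that the theorem of Junge/Ruan has no converse either.

\textbf{C. Amalgams of free groups.}
Both theorems follow from a criterion with two free parameters.

\begin{ltheorem}\label{ThmC}
Let $0<a_j\le b_j\le1$ for $j\ge1$. There is a finitely generated exact sofic group $\Gamma=G_0*_HG_1$, with $G_0$ and $G_1$ free, such that the following hold for $1<p\neq2<\infty$ and $t=|1-\frac2p|$.
\begin{enumerate}
\item If $\sum_ja_j^t=\infty$, then $L_p(\LL\Gamma)$ has the CCAP. Otherwise it fails the OAP.
\item $\Gamma$ has $\APS$ if and only if $\sum_jb_j^t=\infty$.
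\item If $\sum_ja_j<\infty$, then $\Gamma$ fails the AP.
\end{enumerate}
\end{ltheorem}

We first find pairs of finite subsets of a free group which can be separated at cost $a_j^{-t}$ by a Fourier multiplier and at cost $b_j^{-t}$ by a Herz-Schur multiplier, and at no smaller cost even on average. The gap comes from the radial phases of \cite{GPPW26}. We then glue translates of these sets along an infinite graph, so that the estimates add up along a sequence of probability measures escaping to infinity. Telescoping arguments of this kind go back to Enflo \cite{En73} and Davie \cite{Da73}, and are also behind \cite{LS11}. Presenting a group by the cycles of a labelled graph of large girth is an idea of Gromov \cite{Gr03}.

The main difficulty is to prove that the gluing creates no further obstruction. We approximate the constant function on the coset spaces $G_i/H$ and then remove the letters of a word one at a time. The analytic tool is the length reduction formula of Junge/Parcet/Xu \cite{JPX07} and Mei/Ricard/Xu \cite{MRX22}, which we apply to both kinds of multipliers at once.

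\section{Multiplier estimates on free products}

\subsection{Test matrices and length reduction}
Unless stated otherwise, $2<p<\infty$ and $t=1-\frac2p$. Implicit constants may depend on $p$. Write $\|m\|_\rF$ and $\|m\|_\rS$ for the cb-norms of $T_m$ on $L_p(\LL\Gamma)$ and of $H_m$ on $S_p(\Gamma)$. The symbol $*$ stands for either $\rF$ or $\rS$. For $p=\infty$ the two norms have a common value $\|m\|_{M_0A}$ \cite{BoF84}. By the easy half of transference and interpolation,
\begin{equation}\label{norms}
\|m\|_\infty\le\|m\|_\rS\le\|m\|_\rF\le\|m\|_\infty^{1-t}\|m\|_{M_0A}^t.
\end{equation}
Both norms are submultiplicative. They are unchanged by translations, by extension by zero from a subgroup, and by replacing $p$ with $p'$.

If a group acts on a tree and $|g|=d(o,go)$, then $r^{|\cdot|}$ is positive definite for $0<r<1$, and
\begin{equation}\label{tree}
\big\|z^{|\cdot|}\big\|_{M_0A}\le\frac2{1-|z|^2}\quad\text{for }|z|<1,
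\qquad\qquad
\big\|z^{|\cdot|}\big\|_\rS\lesssim1\quad\text{for }|z|=1.
\end{equation}
The first bound is from \cite{PS86,HSS10} and the second is the main inequality of \cite[Section 1]{GPPW26}. We also use the weak amenability of free groups \cite{Ha79} in the following form: for any finite subset there is a finitely supported function equal to $1$ on it, with $M_0A$-norm at most $2$.

A \emph{test matrix of kind} $\rF$ is any finite matrix with entries in $\CC[\Gamma]$. It is \emph{of kind} $\rS$ if it has the form $[c_{ij}\lambda(h_i^{-1}h'_j)]$ with $c_{ij}\in\CC$ and $h_i,h'_j\in\Gamma$, repetitions being allowed. Norms are taken in $L_p(\mathrm{Tr}\otimes\tau)$. The latter matrix has the same norm as $[c_{ij}]$, so
\[
\|m\|_*=\sup\big\{\|T_mx\|_p: x\text{ of kind }*,\ \|x\|_p\le1\big\}.
\]
By \emph{translating} rows or columns we mean multiplying each row on the left, or each column on the right, by some $\lambda(g)$. This preserves the norm and the kind. Given functions $\rho,\kappa$ on the Fourier support of $x$, let $x[\rho\mid\kappa]$ be the block matrix whose $(r,c)$ block is the part of $x$ supported on $\{\rho=r,\ \kappa=c\}$. A dot denotes a constant function. This operation preserves the kind and commutes with multipliers.

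Let $G$ be a free product of groups $A_v$ amalgamated over $H$. For $g\notin H$ write $g=g_1g'$, where $g_1$ is the first letter of a reduced word for $g$. The cosets $g_1H$ and $Hg'$ depend only on $g$. The projection onto words of a given length is completely bounded, see \cite[Section 2]{MRX22}. In our notation, the length reduction formula of \cite[Section 4]{MRX22} says that
\begin{equation}\label{LR}
\|x\|_p\simeq\big\|x[g_1H\mid\cdot\,]\big\|_p+\big\|x[\,\cdot\mid Hg']\big\|_p
\end{equation}
for $x$ supported on words of length at least two, with constants depending only on $p$. It is \cite[Theorem B]{JPX07} in degree two, applied in $G*_HG$ after moving the first letter to the second copy of $G$ by \cite[Theorem 1.3]{MRX22}. The formula extends to all $x$ supported off $H$. Indeed, on words of length one the last term is $\|x\|_p$, and the other is $\|\mathbf E_H(x^*x)\|_{p/2}^{1/2}\le\|x\|_p$.

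If $H$ is trivial and $x$ is supported on single letters $g\in A_v\setminus\{e\}$, the $L_p$ form of Voiculescu's inequality \cite[Theorem A]{JPX07}, valid for all $p\ge2$, reads
\begin{equation}\label{Voi}
\|x\|_p\simeq\big\|x[v\mid v]\big\|_p+\big\|x[g\mid\cdot\,]\big\|_p+\big\|x[\,\cdot\mid g]\big\|_p.
\end{equation}

\begin{lemma}\label{first}
Let $G$ be as above.
\begin{enumerate}
\item Assume that $H$ is trivial. Given $\rho,m\colon G\to\CC$, put $(\rho\diamond m)(g)=\rho(g_1)m(g')$ for $g\neq e$ and $(\rho\diamond m)(e)=0$. Then $\|\rho\diamond m\|_*\lesssim\|\rho\|_*\|m\|_\infty+\|\rho\|_\infty\|m\|_*$.
\item Given a right $H$-invariant function $f$ on one factor $A_v$, put $f^\sharp(g)=f(g_1)$ if $g$ has length at least two and $g_1\in A_v$, and $f^\sharp(g)=0$ otherwise. Then $\|f^\sharp\|_*\lesssim\|f\|_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We bound the multiplier on both terms of \eqref{LR}. For (i), translate the row $g_1$ of $x[g_1\mid\cdot\,]$ by $g_1^{-1}$. The multiplier becomes $T_m$ followed by a scaling of the rows by the values of $\rho$. Symmetrically, on $x[\,\cdot\mid g']$ it becomes $T_\rho$ followed by a scaling of the columns by the values of $m$. For (ii) we may assume that $x$ is supported on words of length at least two. The multiplier scales the rows of $x[g_1H\mid\cdot\,]$. After translating the columns of $x[\,\cdot\mid Hg']$ by inverses of coset representatives, it acts there as the extension of $f$ by zero.
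\end{proof}

\subsection{Graphs with few short cycles}
The next lemma is a form of the known relation between girth and unconditionality in Schatten classes, compare \cite{Ne06}.

\begin{lemma}\label{girth}
Consider a simple bipartite graph on $V\sqcup W$ with finitely many cycles of each length. If $Z=[Z_{vw}]$ is a finite scalar block matrix with $Z_{vw}=0$ unless $v\sim w$, then
\[
\|Z\|_p\lesssim\Big(\sum_v\|Z_{v\bullet}\|_p^p\Big)^{\frac1p}+\Big(\sum_w\|Z_{\bullet w}\|_p^p\Big)^{\frac1p},
\]
where $Z_{v\bullet}$ and $Z_{\bullet w}$ are the block rows and columns. The constant depends on $p$ and the graph.
\end{lemma}

\begin{proof}
Fix an even integer $q\ge p$. A single block is dominated by the right-hand side, so we may delete finitely many edges and assume that there are no cycles of length $\le q$. Take free generators $u_{vw}$ indexed by the edges and set $\widetilde Z=\sum P_vZP_w\otimes\lambda(u_{vw})$, with $P_v,P_w$ the block projections. For $r\ge2$, \eqref{Voi} shows that $\|\widetilde Z\|_r$ is comparable to the right-hand side of the statement with exponent $r$. For $r\in\{2,q\}$ we have $\|\widetilde Z\|_r=\|Z\|_r$. Indeed, the $r$-th powers are sums over closed walks of length $r$, and all of these are homotopically trivial.

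For $y=\sum_gy_g\otimes\lambda(g)$ define $Uy=\sum_{v\sim w}P_vy_{u_{vw}}P_w$. Then
\[
(Uy)_{\bullet w}^*(Uy)_{\bullet w}\le P_w\,(\id\otimes\tau)(y^*y)\,P_w,
\]
so that $\sum_w\|(Uy)_{\bullet w}\|_r^r\le\|y\|_r^r$. The same holds for rows. Hence $U$ is bounded from $L_r$ to $S_r$ for $r\in\{2,q\}$, and for $r=p$ by interpolation. It remains to note that $U\widetilde Z=Z$.
\end{proof}

\subsection{Bounded pointwise limits}
Let $\I_*(\Gamma)$ be the set of pointwise limits of $\|\cdot\|_*$-bounded sequences of finitely supported functions. It is a translation invariant ideal in the algebra of functions with finite $\|\cdot\|_*$-norm. We shall take iterated limits with no control of the constants, and the next result allows this. For the constant function such self-improvement is known, from \cite{LS11} in the Schur case and from \cite{JR03} for the CBAP of hyperlinear groups. We give a direct proof of the version we need.

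\begin{proposition}\label{closed}
Every $\psi\in\I_*(\Gamma)$ is a pointwise limit of finitely supported functions of norm at most $\|\psi\|_*$. Consequently, $\I_*(\Gamma)$ is stable under bounded pointwise limits.
\end{proposition}

\begin{proof}
Let $X_q$ be the $L_q$-space of $\mathcal B(\ell_2)\bar\otimes\LL\Gamma$ if $*=\rF$, and of $\mathcal B(\ell_2\otimes\ell_2\Gamma)$ if $*=\rS$. In this proof $T_m$ denotes the amplified multiplier in either case. The components $x_g=T_{\delta_g}x$ define a grading by $\Gamma$. Let $X_q(D)$ consist of the sums of components indexed by a finite symmetric set $D$. Put $q=p'$.

\emph{Step 1. Given $D$ and $\varepsilon>0$, there is a finite $D'\supset D$ such that the unit ball of $X_p(D')$ norms $X_q(D)$ up to a factor $1+\varepsilon$.} Let $x\in X_q(D)$ have norm one, and set
\[
s=\Big(\sum_{g\in D}x_g^*x_g+x_gx_g^*\Big)^{\frac12},\qquad P_i=\one_{[2^i,2^{i+1})}(s)\quad(i\in\ZZ).
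\]
These operators have degree $e$, and $\sum_i2^{iq}\tr P_i\le\|s\|_q^q\le(2|D|)^q$. We have $x=\sum_{i,j}P_ixP_j$ and $\|P_ixP_j\|_\infty\le2|D|\,2^{\min(i,j)}$. With $k=\max(i,j)$, it follows that
\[
\|P_ixP_j\|_q^q\le(2|D|)^q\,2^{-q|i-j|}\,2^{kq}\tr P_k.
\]
Partition $\ZZ$ into intervals $b$ of length $L$ with a uniformly random offset. Put $R_b=\sum_{i\in b}P_i$, $z_b=R_bxR_b$ and $z=\sum_bz_b$. For fixed $n$ the blocks $P_ixP_{i+n}$ have orthogonal supports, and each is discarded with probability at most $|n|/L$. Hence, for some offset,
\[
\|x-z\|_q\le(2|D|)^2\sum_{n\in\ZZ}2^{-|n|}(|n|/L)^{\frac1q}.
\]
This is small if $L$ is large in terms of $|D|$ and $\varepsilon$. Let $\sigma_b=2^{\min b}$. Then $\|z_b\|_\infty\le|D|2^L\sigma_b$ and $\sum_b\sigma_b^q\tr R_b\le(2|D|)^q$. Choose a polynomial $Q$ with $|rQ(r^2)-r^{q-1}|\le\eta$ on $[0,|D|2^L]$, and set
\[
y=\sum_b\sigma_b^{q-2}Q(z_b^*z_b/\sigma_b^2)\,z_b^*.
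\]
Since $(q-1)p=q$, the distance in $X_p$ from $y$ to $|z|^{q-2}z^*$ is at most $\eta(2|D|)^{q/p}$. For small $\eta$, both $\|y\|_p$ and $\tr(xy)$ are thus close to $1$. The components of $y$ lie in a finite set depending only on $D$ and $Q$, which proves the claim.

By the Hahn-Banach theorem and reflexivity, Step 1 has the following consequence. Every $x\in X_p$ has the same components on $D$ as some $x'\in X_p(D')$ with $\|x'\|_p\le(1+\varepsilon)\|x\|_p$. From now on we choose $D'$ so that even $\|x'\|_p^p\le(1+\varepsilon)\|x\|_p^p$.

\emph{Step 2. Averaging.} Let $\psi$ be a limit of finitely supported functions of norm at most $C$. Fix $\varepsilon$, an integer $J$ and a finite symmetric set $D_1$. Choose recursively such functions $m_1,\dots,m_J$ and finite symmetric sets $D_1\subset\dots\subset D_{J+1}$ with
\[
\sum_{g\in D_j'}|m_j(g)-\psi(g)|\le\varepsilon,\qquad\supp m_j\subset D_{j+1}.
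\]
Given $x\in X_p$ of norm one, let $r_j$ be the least norm of an element with the same components as $x$ on $D_j$. Then $r_1\le\dots\le r_{J+1}\le1$. By Step 1 there is such an element $x^j\in X_p(D_j')$ with $\|x^j\|_p^p\le r_j^p+\varepsilon$. The midpoint of $x^j$ and $x^{j+1}$ has norm at least $r_j$, so Clarkson's inequality gives
\[
2^{-p}\|x^{j+1}-x^j\|_p^p\le r_{j+1}^p-r_j^p+\varepsilon.
\]
Now $T_{m_j}x=T_{m_j}x^j+T_{m_j}(x^{j+1}-x^j)$. Averaging in $j$ yields
\[
\Big\|\frac1J\sum_{j=1}^Jm_j\Big\|_*\le(1+\varepsilon)(\|\psi\|_*+\varepsilon)+2C\Big(\frac1J+\varepsilon\Big)^{\frac1p}.
\]
This average is $\varepsilon$-close to $\psi$ on $D_1$. Rescaling gives the first assertion, and a diagonal argument gives the second.
\end{proof}

\section{Separating two subsets of a free group}

\subsection{Radial and cyclic measures}
Write $\nu(m)=\sum_g\nu(g)m(g)$, and let $\av_E$ be the uniform probability on a finite set $E$. Our obstructions only use ordinary multiplier norms on cosets of free subgroups. For $r\in\{1,2\}$ and a function $m$ on a group, let $[m]_r$ be the supremum of the operator norms on $L_p(\LL\FF_s)$ of the multipliers with symbols
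\[
w\mapsto m(g\,\iota(w)\,h).
\]
Here $1\le s\le r$, $\iota$ is an embedding of $\FF_s$, and $g,h$ are arbitrary. These quantities are invariant under translations and inversion, and do not increase under restriction to subgroups. Transference on $\ZZ$ \cite{NR11} gives
\begin{equation}\label{cyc}
[m]_1\le\|m\|_\rS.
\end{equation}
In this section, all the upper bounds in terms of $[m]_r$ also hold for $p=\infty$ and $t=1$. The objects we construct do not depend on $p$.

If $c$ has infinite order, then
\begin{equation}\label{VP}
\Big|\sum_{j=1}^n\nu(j)m(gc^j)\Big|\lesssim n^{\frac1p}\Big\|\sum_{j=1}^n\nu(j)z^j\Big\|_{L_\infty(\TT)}[m]_1.
\end{equation}
To see this, apply the multiplier to the polynomial and pair the result with a de la Vallée Poussin kernel, whose $L_{p'}$-norm is $\lesssim n^{1/p}$.

The next lemma is a dual and localized form of the counterexample in \cite[Section 2.2]{GPPW26}. As there, we compare a peak in the interior of the radial spectrum with a peak at its edge.

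\begin{lemma}\label{radial}
For each integer $N\ge1$ there is a finitely supported real function $\nu$ on $\FF_2\setminus\{e\}$ with $\sum\nu=0$ and $\sum|\nu|=1$, and a function $\chi\colon\FF_2\to[-1,1]$ equal to the sign of $\nu$ on its support, such that
\[
|\nu(m)|\lesssim N^{-t}[m]_2,\qquad\|\chi\|_\rF\lesssim N^t,\qquad\|\chi\|_\rS\lesssim1.
\]
\end{lemma}

\begin{proof}
Let $\Sigma_l$ be the sphere of radius $l$. The radial subalgebra is $L_\infty[0,\pi]$ with a trace comparable to $\sin^2\theta\,d\theta$, and for $l\ge1$
\[
Q_l:=|\Sigma_l|^{-\frac12}\sum_{w\in\Sigma_l}\lambda(w)=\frac{\sqrt3}2\,\frac{\sin(l+1)\theta-\frac13\sin(l-1)\theta}{\sin\theta},
\]
see \cite{FP83}. Fix a smooth even function $0\le h\le1$, supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Define
\[
y_l=h\Big(\frac{l-2N-1}N\Big),\qquad x_l=\cos\Big(\frac{\pi l}2\Big)y_l,\qquad x=\sum_lx_lQ_l,\qquad y=\sum_ly_lQ_l.
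\]
The coefficients vanish unless $2\le l\le4N$. By Poisson summation, $Y(\theta)=\sum y_le^{il\theta}$ satisfies $|Y|+N^{-1}|Y'|\lesssim N(1+N|\theta|)^{-4}$ on $[-\pi,\pi]$. Consequently, on $[0,\pi]$,
\[
|y(\theta)|\lesssim\frac{N(1+N\theta)^{-4}}{\sin\theta},\qquad|x(\theta)|\lesssim N\big(1+N|\theta-\tfrac\pi2|\big)^{-3}.
\]
For the second bound outside $[\frac\pi4,\frac{3\pi}4]$, apply the mean value theorem to $x(\theta)\sin\theta$, which vanishes at $0$ and $\pi$. Integration gives $\|x\|_p\lesssim N^{1-1/p}$ and $\|y\|_{p'}\lesssim N^{2-3/p'}$. Thus
\[
\Big|\sum_lx_ly_l\,\av_{\Sigma_l}(m)\Big|=|\tau(T_m(x)y)|\lesssim N^{1-t}[m]_2.
\]
We have $\sum|x_ly_l|\ge N$, and $\sum x_ly_l=0$ because the summand is odd about $l=2N+1$. So the normalization of $\sum x_ly_l\av_{\Sigma_l}$ is the required $\nu$.

Take $\chi(w)=\cos(\pi|w|/2)\,h(|w|/4N)$. For $\rho\in\{1,e^{-1/N}\}$, the sequence $\rho^{-l}h(l/4N)$ is a fixed test function evaluated at $l/N$. It is therefore the Fourier transform of a measure of uniformly bounded mass on $\TT$. Hence $\chi$ is the integral of $z^{|\cdot|}$ against a measure of bounded mass on the circle $|z|=\rho$. By \eqref{tree}, the first choice of $\rho$ gives $\|\chi\|_\rS\lesssim1$ and the second gives $\|\chi\|_{M_0A}\lesssim N$. Conclude by \eqref{norms}.
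\end{proof}

\begin{lemma}\label{atom}
Given $0<a\le b\le1$, there are finitely supported probability measures $\nu^\pm$ on $\FF_3\setminus\{e\}$ and a function $\theta$ on $\FF_3$, equal to $1$ on $\supp\nu^-$ and to $0$ on $\supp\nu^+$, such that
\[
|\nu^+(m)-\nu^-(m)|\lesssim\min\big\{a^t[m]_2,\ b^t[m]_1\big\},\qquad\|\theta\|_\rF\lesssim a^{-t},\qquad\|\theta\|_\rS\lesssim b^{-t}.
\]
\end{lemma}

\begin{proof}
Write $\FF_3=\FF_2*\langle c\rangle$ and take $\nu,\chi$ from Lemma \ref{radial} with $N=\lceil1/a\rceil$. Let $n$ be the least power of two with $n\ge b^{-2}$. The Rudin-Shapiro signs $\epsilon_1,\dots,\epsilon_n$ satisfy $|\sum\epsilon_jz^j|\le\sqrt{2n}$ on $\TT$. Let $\nu^\pm$ be the positive and negative parts of the measure with mass $2\nu(w)\epsilon_j/n$ at $wc^j$. Summing first in $w$ gives the bound $a^t[m]_2$. Summing first in $j$ and using \eqref{VP} gives $b^t[m]_1$. The function $\epsilon=\sum\epsilon_j\delta_{c^j}$ has $M_0A$-norm at most $\sqrt n$, so $\|\epsilon\|_*\lesssim b^{-t}\le a^{-t}$. By Lemma \ref{first}(i), $\theta=\frac12(1-\chi\diamond\epsilon)$ has the stated properties.
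\end{proof}

\subsection{Sets of prescribed size}
In order to glue these measures, we make them uniform and let their supports grow slowly. Fix the sequences $(a_j)$ and $(b_j)$ of Theorem \ref{ThmC}, and put $d_k=2^{3+\lceil\sqrt k\rceil}$ for $k\ge0$. The sequence $\eta_k=(k+1)^2d_k^{-t/2}$ is summable for every $t>0$.

\begin{proposition}\label{sets}
There are even integers $2\le k_1<k_2<\cdots$ and, for each $k\ge0$, disjoint sets $E_k^\pm\subset\FF_4$ with the following properties.
\begin{enumerate}
\item $|E_k^-|=d_k$, $|E_k^+|=4d_k$, and $E_k^-$ contains $e$ and a generating set of $\FF_4$.
\item If $k\in\{k_j,k_j+1\}$, then
\[
|\av_{E_k^+}(m)-\av_{E_k^-}(m)|\lesssim\eta_k[m]_1+\min\big\{a_j^t[m]_2,\ b_j^t[m]_1\big\}.
\]
For all other $k$ the same holds without the last term.
\item If $k\in\{k_j,k_j+1\}$, there is a function $\theta_k$ equal to $1$ on $E_k^-$ and to $0$ on $E_k^+$, with $\|\theta_k\|_\rF\lesssim a_j^{-t}$ and $\|\theta_k\|_\rS\lesssim b_j^{-t}$.
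\end{enumerate}
\end{proposition}

\begin{proof}
Write $\FF_4=\FF_3*\langle u\rangle$. Apply Lemma \ref{atom} to $(a_j,b_j)$ and take $k_j$ larger than the sizes of the resulting supports. Use these measures $\nu^\pm$ for $k\in\{k_j,k_j+1\}$, and use $\nu^+=\nu^-=\delta_e$ for the other $k$.

Fix $k$ and put $n=5d_k$. There is a permutation $\pi$ of $\{1,\dots,n\}$ such that every subinterval $I$ satisfies
\[
\Big\|\sum_{i\in I}z^{\pi(i)}-\frac{|I|}n\sum_{i=1}^nz^i\Big\|_{L_\infty(\TT)}\lesssim\sqrt{n\log n}.
\]
A random permutation works, by Hoeffding's inequality for sampling without replacement and a union bound over the intervals and the roots of unity of order $n^2$. Split $\{1,\dots,n\}$ into intervals $I^-$ and $I^+$ of sizes $d_k$ and $4d_k$. Split $I^\pm$ into intervals $I_w^\pm$, indexed by $w\in\supp\nu^\pm$, whose sizes are within $1$ of $\nu^\pm(w)|I^\pm|$. Let
\[
E_k^\pm=\big\{wu^{\pi(i)}:w\in\supp\nu^\pm,\ i\in I_w^\pm\big\}.
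\]
Applying \eqref{VP} on each of the at most $k+1$ cosets $w\langle u\rangle$ gives
\[
\Big|\av_{E_k^\pm}(m)-\frac1n\sum_{i=1}^n\nu^\pm\big(m(\,\cdot\,u^i)\big)\Big|\lesssim(k+1)\,n^{-\frac t2}\sqrt{\log n}\;[m]_1\lesssim\eta_k[m]_1.
\]
This proves (ii), and (iii) holds with $\theta_k=\theta\diamond1$ by Lemma \ref{first}(i). To obtain (i), replace five points of $E_k^-$ by $e$, $u^{-1}$ and the generators of $\FF_3$, and redefine $\theta_k$ to be $1$ at these points. Only the constants are affected.
\end{proof}

\section{The group and the failure of approximation}

\subsection{Gluing along a graph}
We use the switching argument of Erdős/Sachs \cite{ES63}.

\begin{lemma}\label{graph}
There is a connected simple graph $\Delta$ whose vertices are partitioned into finite levels $V_0,V_1,\dots$, with edges only between consecutive levels, such that:
\begin{enumerate}
\item each vertex of $V_k$ has $4d_k$ neighbors in $V_{k+1}$ and, if $k\ge1$, $d_k$ neighbors in $V_{k-1}$;
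\item there are no $4$-cycles, and there are finitely many cycles of each length.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $l_k=4+\lfloor k^{1/3}\rfloor$ and choose $M$ with $2^{M+k}>2(5d_{k+1})^{l_k+2}$ for all $k$. Take $|V_0|=2^M$ and $|V_{k+1}|=4d_k|V_k|/d_{k+1}$. These are integers and $|V_k|\ge2^{M+k}$.

Suppose the graph has been built up to level $k$. Add edges between $V_k$ and $V_{k+1}$ with the required degrees, allowing double edges as $2$-cycles. Do so in a way that maximizes the least length $l$ of a cycle through a new edge, and then minimizes the number of such cycles of length $l$. We claim that $l>l_k$. Otherwise, let $vw$ be a new edge on one of them. By the choice of $M$ there is a new edge $v'w'$ at distance more than $l_k$ from it, where $v,v'\in V_k$. Replace these edges by $vw'$ and $v'w$. A cycle created in this way either contains an old path between the two removed edges, or is spliced from old cycles through each of them. Its length exceeds $l$ in both cases, contradicting our choice.

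Hence a cycle with top level $k+1$ has length more than $l_k$, which gives (ii). Finally, pass to a connected component.
\end{proof}

Write $N(v)$ for the set of neighbors of $v$. For $v\in V_k$ take a copy $A_v$ of $\FF_4$ and an injection $\ell_v\colon N(v)\to A_v$, which maps the upper neighbors onto $E_k^+$ and the lower neighbors, if any, onto $E_k^-$. The \emph{parity} of a vertex is that of its level. For $i\in\{0,1\}$, let $G_i$ be the free product of the groups $A_v$ with $v$ of parity $i$. For such $v$ and $w\in N(v)$ set
\[
\alpha_i(w\to v)=\ell_v(w),\qquad\alpha_i(v\to w)=\ell_v(w)^{-1},
\]
and extend $\alpha_i$ multiplicatively to paths, from left to right. A path $w_0,v_1,w_1,\dots,v_n,w_n$ without backtracking, with the $v_r$ of parity $i$, is sent to the reduced word with letters $\ell_{v_r}(w_{r-1})\ell_{v_r}(w_r)^{-1}$. Therefore, if $o\in V_0$, both $\alpha_0$ and $\alpha_1$ are injective on $H=\pi_1(\Delta,o)$. The group of Theorem \ref{ThmC} is the resulting amalgam
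\[
\Gamma=G_0*_HG_1.
\]

\subsection{The coset spaces}\label{cosets}
Fix $i$, write $G=G_i$, and let $V$ be the set of vertices of parity $i$. Attach leaves to each $v\in V$ so that $\ell_v$ extends to a bijection $N(v)\to A_v$. Whenever we work with $G/H$, the notation $N(v)$ refers to this enlarged graph, which has the same cycles as $\Delta$. Let $W=\bigcup_{v\in V}N(v)$.

Let $\Omega$ be the set of formal expressions $g_1\cdots g_nw$, where $n\ge0$, $w\in W$, the word is reduced with $g_r\in A_{v_r}$, and $w\notin N(v_n)$ if $n\ge1$. We call $\delta=n$ the \emph{depth}, so that $W=\{\delta=0\}$. The group $A_v$ acts on $N(v)$ by $\ell_v(gw)=g\ell_v(w)$, and on the rest of $\Omega$ by left multiplication of words. Each of these actions is free, and together they define an action of $G$.

Apply the letters of a reduced word $g=g_1\cdots g_n$ to a point $w\in W$, starting from the right. Once the point has left $W$, each further letter is prefixed to its expression and increases the depth by one. In particular,
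\begin{equation}\label{convex}
gw\in W\quad\Longleftrightarrow\quad g_{r+1}\cdots g_nw\ \text{ and }\ g_r\cdots g_nw\ \text{ lie in }N(v_r)\text{ for all }r.
\end{equation}
Thus, for $w,w'\in W$, we have $gw=w'$ exactly when $g=\alpha_i(\gamma)$ for a path $\gamma$ from $w'$ to $w$. It follows that $\Omega\simeq G/H$ as $G$-sets, where $w\in W$ corresponds to $\alpha_i(\gamma)^{-1}H$ for any path $\gamma$ from $o$ to $w$.

\begin{proposition}\label{structure}
The group $\Gamma$ is finitely generated, exact and sofic.
\end{proposition}

\begin{proof}
Every vertex has a descending path to the finite set $V_0$. Hence the subgraph $\Delta_k$ on the levels $\le k$ is connected for all $k$ beyond some $k_*$. Let $v\in V_{k+1}$ for such $k$, and let $w,w'$ be lower neighbors of $v$. Take a loop at $o$ which runs once through $w,v,w'$ and otherwise stays in $\Delta_k$. The relation $\alpha_0=\alpha_1$ on this loop expresses $\ell_v(w)\ell_v(w')^{-1}$ in terms of factors of level $\le k$. These elements generate $A_v$ by Proposition \ref{sets}(i). So finitely many factors generate $\Gamma$. Amalgams of exact groups are exact by \cite{Dy04}.

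Next, $H$ is malnormal in $G$. Equivalently, an element $g\neq e$ fixes at most one point of $\Omega$. We may assume that $g=g_1\cdots g_n$ is cyclically reduced. If $n=1$ there are no fixed points, so let $v_1\neq v_n$. On a point of positive depth, one of $g^{\pm1}$ increases the depth. A fixed point in $W$ lies in $N(v_1)\cap N(v_n)$ by \eqref{convex}, and this set has at most one element.

The same argument applies to the group $\Gamma_k$ built from $\Delta_k$ instead of $\Delta$. Thus $\Gamma_k$ is an amalgam of finitely generated free groups over a finitely generated malnormal subgroup. It is hyperbolic with quasiconvex edge group \cite{BeF92,KM98}, hence residually finite by Wise's hierarchy theorem \cite{Wi21}. Being the direct limit of the $\Gamma_k$, the group $\Gamma$ is sofic.
\end{proof}

\subsection{The obstruction}
The relations of $\Gamma$ allow us to place the edges of $\Delta$ in $\Gamma$ in a way which is compatible with the labels at both ends.

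\begin{proof}[Proof of Theorem \ref{ThmC}: negative assertions]
For a vertex $v$ of $\Delta$ and a path $\gamma$ from $o$ to $v$, put $s_v=\alpha_0(\gamma)^{-1}\alpha_1(\gamma)$. This does not depend on $\gamma$, since $\alpha_0=\alpha_1$ on $H$. If $v$ is even and $w\sim v$, then $s_w=\ell_v(w)s_v\ell_w(v)$. We can therefore define
\[
\xi_{vw}=\ell_v(w)\,s_v=s_w\,\ell_w(v)^{-1}.
\]
Let $\mu_k(m)$ be the average of $m(\xi_{vw})$ over the edges between $V_k$ and $V_{k+1}$. For $g\in A_v$ put $m_v(g)=m(gs_v)$ if $v$ is even, and $m_v(g)=m(s_vg^{-1})$ if $v$ is odd. Grouping the edges by their endpoint in $V_k$ gives, for $k\ge1$,
\[
\mu_k(m)=\frac1{|V_k|}\sum_{v\in V_k}\av_{E_k^+}(m_v),\qquad
\mu_{k-1}(m)=\frac1{|V_k|}\sum_{v\in V_k}\av_{E_k^-}(m_v).
\]
So $\mu_k$ is a finitely supported probability measure with atoms of mass at most $1/(4d_k)$. In particular, $\mu_k(m)\to0$ for $m\in c_0(\Gamma)$. Since $[m_v]_r\le[m]_r$, Proposition \ref{sets}(ii) gives numbers $\varepsilon_k\to0$ such that
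\begin{equation}\label{Cauchy}
\sup_{l\ge k}|\mu_l(m)-\mu_k(m)|\le\varepsilon_k[m]_r\qquad\text{for all }m.
\end{equation}
This holds with $r=1$ if $\sum b_j^t<\infty$, and with $r=2$ if $\sum a_j^t<\infty$.

If $\sum b_j^t<\infty$, then \eqref{cyc} and \eqref{Cauchy} give $|\mu_k(m)|\le\varepsilon_k\|m\|_\rS$ for finitely supported $m$. As $\mu_k(1)=1$, this excludes $\APS$ for $p$ and $p'$.

If $\sum a_j<\infty$, we use \eqref{Cauchy} with $p=\infty$, where $[m]_2\le\|m\|_{M_0A}$. The measures $\mu_k$ converge in the predual of $M_0A(\Gamma)$. Their limit vanishes on finitely supported functions and takes the value $1$ on the constant function. So $\Gamma$ fails the AP.

Finally, let $\sum a_j^t<\infty$ and $q\in\{p,p'\}$. For a completely bounded map $T$ on $L_q(\LL\Gamma)$, put $m_T(g)=\tau(\lambda(g)^*T\lambda(g))$. We claim that $[m_T]_2\le\|T\|_\cb$. Fix $\iota,g,h$ as in the definition of $[\,\cdot\,]_2$ and polynomials $x,y\in\CC[\FF_s]$. Let $\pi$ be the regular representation of a finite quotient of $\FF_s$ into which the union of their supports injects, and set
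\[
X=\sum_wx_w\,\pi(w)\otimes\lambda(g\iota(w)h),\qquad Y=\sum_wy_w\,\pi(w)\otimes\lambda(g\iota(w)h).
\]
For the normalized trace, Fell's absorption principle gives $\|X\|_q=\|x\|_q$ and $\|Y\|_{q'}=\|y\|_{q'}$. The trace of $Y^*(\id\otimes T)X$ is $\sum_wx_w\overline{y_w}\,m_T(g\iota(w)h)$. This proves the claim, because multiplier norms on $L_p$ and $L_{p'}$ agree.

By \eqref{Cauchy}, the functionals $T\mapsto\mu_k(m_T)$ converge in norm to some $\omega$ with $\omega(\id)=1$. If $T$ has finite rank, then $m_T\in c_0(\Gamma)$ by the Riemann-Lebesgue lemma, so $\omega(T)=0$. The map $T\mapsto\id\otimes T$ identifies the completely bounded maps isometrically with a weak-$*$ closed space of operators on the reflexive space $S_q[L_q(\LL\Gamma)]$. Being a norm limit of weak-$*$ continuous functionals, $\omega$ is weak-$*$ continuous. It is thus an absolutely convergent sum of vector functionals. Taking direct sums, we can write $\omega(T)=\langle(\id\otimes T)X,Y\rangle$ with a single $X\in S_q[L_q(\LL\Gamma)]$. By \cite[Theorem 1.5]{Pi98}, $X=AX'B$ with $A,B\in S_{2q}$ and $X'\in\mathcal K\otimes_{\min}L_q(\LL\Gamma)$. A net realizing the OAP would therefore satisfy $0=\omega(T_\alpha)\to1$, which is absurd.
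\end{proof}

\section{Construction of the approximations}

Throughout this section $c_j=a_j^t$ if $*=\rF$ and $c_j=b_j^t$ if $*=\rS$, and we assume that $\sum_jc_j=\infty$. Constants may depend on $\Delta$. Our goal is to prove that $1\in\I_*(\Gamma)$.

\subsection{Multipliers on the coset spaces}
We keep the notation of Subsection \ref{cosets} and fix $w_0\in W$. The \emph{lift} of $f\colon\Omega\to\CC$ is the function $g\mapsto f(gw_0)$ on $G$, and $\|f\|_*$ denotes its norm. Any other base point in $\Omega$ gives a right translate, with the same norm. For $v\in V$, let $f_v=f\circ\ell_v^{-1}\colon A_v\to\CC$. The key estimate says that norms of functions on $W$ can be computed one factor at a time.

\begin{proposition}\label{local}
If $f$ is supported on $W$, then $\|f\|_*\lesssim\sup_{v\in V}\|f_v\|_*$.
\end{proposition}

\begin{proof}
Let $K$ be the supremum, so that $\|f\|_\infty\le K$, and let $m$ be the lift of $f$. Write reduced words as $g=g_1g'=g_1g_2g''$ with $g_r\in A_{v_r}$. By \eqref{convex}, for $g\neq e$,
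\begin{equation}\label{symbol}
m(g)=\begin{cases}f_{v_1}\big(g_1\ell_{v_1}(g'w_0)\big)&\text{if }g'w_0\in N(v_1),\\0&\text{otherwise.}\end{cases}
\end{equation}
Let $x$ be a test matrix of kind $*$, supported on words of length at least two. Apply \eqref{LR} to $x$, and then to $x[g_1\mid\cdot\,]$ with its rows translated by $g_1^{-1}$. We obtain
\[
\|x\|_p\simeq\big\|x[\,\cdot\mid g']\big\|_p+\big\|x[g_1\mid g'']\big\|_p+\big\|x[g_1g_2\mid\cdot\,]\big\|_p.
\]
After translation the first two matrices are supported on single letters. By \eqref{Voi}, $\|x\|_p$ is comparable to the sum of the norms of
\begin{gather*}
x[\,\cdot\mid g],\qquad x[v_1\mid v_1,g'],\qquad x[g_1\mid g'],\\
x[g_1,v_2\mid v_2,g''],\qquad x[g_1g_2\mid g''],\qquad x[g_1g_2\mid\cdot\,].
\end{gather*}
The same is true of $T_mx$. It suffices to show that $T_m$ increases each of these six norms by a factor $\lesssim K$.

On the first matrix, $T_m$ scales the columns by values of $f$.

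The second matrix is block diagonal in $v=v_1$. In the block $v$, the multiplier kills the columns with $g'w_0\notin N(v)$. Translate each remaining column by $(g')^{-1}\ell_v(g'w_0)$. The result is a test matrix of kind $*$ with entries in $\CC[A_v]$. By \eqref{symbol}, the multiplier acts on it as $T_{f_v}$.

The third matrix becomes a scalar matrix $X$ after translation, and $T_m$ turns it into its Schur product $Z$ with the symbol \eqref{symbol}. Discard the columns with $g'w_0\notin W$. Group the rows according to $v=v_1$ and the columns according to $w=g'w_0$. Then $Z_{vw}=0$ unless $v\sim w$. On the block row $v$ the symbol is a Herz-Schur symbol of $f_v$ with some columns set to zero, so
\[
\|Z_{v\bullet}\|_p\le\|f_v\|_\rS\|X_{v\bullet}\|_p\le K\|X_{v\bullet}\|_p.
\]
On the block column $w$ the symbol depends only on the row, so $\|Z_{\bullet w}\|_p\le K\|X_{\bullet w}\|_p$. Since $p\ge2$, both $\sum_v\|X_{v\bullet}\|_p^p$ and $\sum_w\|X_{\bullet w}\|_p^p$ are at most $\|X\|_p^p$. Lemma \ref{girth} gives $\|Z\|_p\lesssim K\|X\|_p$.

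In the last three matrices, the row determines $g_1$ and $v_2$. By \eqref{convex}, $m(g)\neq0$ forces $g'w_0\in N(v_1)\cap N(v_2)$. As there are no $4$-cycles, this set is empty or consists of one point $w$. On the given row, the symbol is accordingly zero or
\[
m(g)=f(g_1w)\,\one_{\{gw_0=g_1w\}}.
\]
This is a constant times the indicator function of a left coset of the stabilizer $H'$ of $w_0$. After translating the rows, $T_m$ is the conditional expectation onto $\LL H'$ followed by a scaling of the rows. Its norm is at most $K$.

For words of length one, \eqref{Voi} produces only the first three matrices, with $g'=e$, and the same estimates apply. The coefficient at $e$ is multiplied by $f(w_0)$.
\end{proof}

\begin{proposition}\label{depth}
For every $n\ge0$, the indicator function of $\{\delta=n\}$ is the pointwise limit of a $\|\cdot\|_*$-bounded sequence of functions with finite support contained in $\{\delta=n\}$.
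\end{proposition}

\begin{proof}
We start with $n=0$. Let $\kappa_j$ be the element of $\{k_j,k_j+1\}$ of parity $i$. Given $J$, the divergence of $\sum c_j$ provides a finitely supported sequence $0\le r_j\le c_j$ with sum $1$, vanishing for $j<J$. Set $\phi(k)=\sum_{j:\,\kappa_j>k}r_j$. For $v\in V$ of level $k$, define
\[
f_v=\begin{cases}\phi(k)+r_j\theta_k&\text{if }k=\kappa_j\text{ for some }j,\\ \phi(k)&\text{otherwise.}\end{cases}
\]
Then $f_v\circ\ell_v$ equals $\phi(k+1)$ on the upper neighbors of $v$ in $\Delta$, and $\phi(k-1)$ on the lower ones. Each added leaf belongs to a single $N(v)$. Hence these functions come from one function $f$ on $W$. Proposition \ref{sets}(iii) gives $\|f_v\|_*\lesssim1$. Moreover, $f_v=1$ below level $\kappa_J$, and $f_v=0$ for all but finitely many $v$.

Multiply each $f_v$ by a finitely supported function of $M_0A$-norm at most $2$ which equals $1$ on $E_k^\pm$ and on the ball of radius $J$ in $A_v$. This changes $f$ only at the added leaves. We obtain finitely supported functions $f^J\to\one_W$, which are uniformly bounded in norm by Proposition \ref{local}. The same proposition shows that the lift $m_W$ of $\one_W$ has finite norm.

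Assume now that $f^J$ is a suitable sequence for depth $n$, with lifts $m^J$. Since $G$ is free, there are finitely supported $\rho^J\to1$ on $G$ with bounded $M_0A$-norms. A point of depth $n+1$ is uniquely of the form $g_1\omega$, where $g_1$ is the first letter of its expression and $\delta(\omega)=n$. Assign to it the value $\rho^J(g_1)f^J(\omega)$, and assign zero to the points of other depths. These functions are finitely supported and tend to $\one_{\{\delta=n+1\}}$. By the description of the action preceding \eqref{convex}, their lifts are
\[
(\rho^J\diamond m^J)(1-m_W).
\]
They are uniformly bounded in norm by Lemma \ref{first}(i).
\end{proof}

\subsection{A square complex}
The bounds in Proposition \ref{depth} deteriorate with the depth. We compensate for this with a length function on $\Gamma$, in the manner of Mizuta \cite{Mi08}. Write $\delta_i$ for the depth on $G_i/H$. From now on, letters and word length refer to the decomposition $\Gamma=G_0*_HG_1$.

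\begin{lemma}\label{square}
There is a subadditive function $|\cdot|\colon\Gamma\to\{0,1,2,\dots\}$ such that:
\begin{enumerate}
\item $r^{|\cdot|}$ is positive definite for $0<r<1$, and $\|\one_{\{|\cdot|=n\}}\|_{M_0A}\lesssim(n+1)^2$;
\item on any set where $|\cdot|$ is bounded, the word length is bounded, and so is $\delta_i(g_1H)$ for the words of length at least two with first letter $g_1\in G_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_i$ be the Bass-Serre tree of the free product $G_i$. Its vertices are the elements $g\in G_i$ and the cosets $gA_v$, with $g$ adjacent to $gA_v$. Send a path $\gamma$ in $\Delta$ starting at $o$ to $\alpha_i(\gamma)A_v$ if it ends at a vertex $v$ of parity $i$, and to $\alpha_i(\gamma)$ otherwise. This defines a locally injective $H$-equivariant graph map from the universal cover $\widetilde\Delta$ to $T_i$, and hence an isomorphism onto a subtree $S_i$.

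Form a complex $\mathcal X$ from the trees $gT_i$, indexed by $\Gamma/G_i$, and the strips $g(\widetilde\Delta\times[0,1])$, indexed by $\Gamma/H$, by attaching each strip to $gS_0$ and $gS_1$. The pieces are arranged along the Bass-Serre tree of the amalgam, so $\mathcal X$ is simply connected. Its vertex links are simple bipartite graphs, so it is a $\mathrm{CAT}(0)$ square complex \cite[Chapter II.5]{BH99}. Projecting trees onto subtrees and collapsing strips gives a retraction onto $T_i$ which does not increase distances. Thus $T_i$ is isometrically embedded. Let $x_i$ be the vertex $e$ of $T_i$, and put $|g|=d(x_0,gx_0)$ for the graph metric $d$.

Every square has two opposite edges in the trees and two across a strip. The hyperplanes therefore form two $\Gamma$-invariant families, each consisting of disjoint hyperplanes. Hence $d$ is the sum of the distances in the two dual trees. This gives positive definiteness, and \eqref{tree} gives $\|z^{|\cdot|}\|_{M_0A}\le4(1-|z|^2)^{-2}$. Cauchy's formula on the circle $|z|=1-\frac1{n+2}$ completes (i).

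For (ii), let $g$ have length $n\ge2$ and first letter $g_1\in G_i$. A shortest path from $x_i$ to $gx_i$ has length at most $|g|+2d(x_0,x_1)$. It crosses at least $n-1$ strips, which bounds $n$. It also meets $g_1S_i$. So some vertex $h=g_1\alpha_i(\gamma)\in G_i$ of $g_1S_i$ lies at bounded distance from $x_i$ in $T_i$, and $h$ is a product of boundedly many elements of the groups $A_v$. Since $g_1H=h\,\alpha_i(\gamma)^{-1}H\in hW$, its depth is bounded.
\end{proof}

\subsection{End of the proofs}
We can now shorten words inductively.

\begin{proof}[Proof of Theorem \ref{ThmC}: positive assertions]
The structural properties of $\Gamma$ are in Proposition \ref{structure}. We claim that $\psi\in\I_*(\Gamma)$ whenever $\|\psi\|_*<\infty$ and $|\cdot|$ is bounded on $\supp\psi$. By Lemma \ref{square}(ii) we may argue by induction on the largest word length $d$ in the support. The groups $G_0$, $G_1$ and $H$ are free, so
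\[
\one_{G_0\cup G_1}=\one_{G_0}+\one_{G_1}-\one_H\in\I_*(\Gamma).
\]
This settles the case $d\le1$, because $\I_*(\Gamma)$ is an ideal.

Let $d\ge2$. If $f$ is the indicator function of one coset $g_1H\subset G_i$, then $\psi f^\sharp$ has finite norm by Lemma \ref{first}(ii). The function $g\mapsto(\psi f^\sharp)(g_1g)$ is supported on words of length at most $d-1$, and $|\cdot|$ is bounded on its support. By induction, $\psi f^\sharp\in\I_*(\Gamma)$. The same then holds for every finitely supported $f$ on $G_i/H$. By Proposition \ref{depth}, Lemma \ref{first}(ii) and Proposition \ref{closed}, it holds for $f=\one_{\{\delta_i\le n\}}$ as well. For large $n$, Lemma \ref{square}(ii) gives
\[
\psi=\psi\,\one_{G_0\cup G_1}+\psi\,\one_{\{\delta_0\le n\}}^\sharp+\psi\,\one_{\{\delta_1\le n\}}^\sharp,
\]
and the claim follows.

By Lemma \ref{square}(i), the series $r^{|\cdot|}=\sum_nr^n\one_{\{|\cdot|=n\}}$ converges in norm for $0<r<1$. So $r^{|\cdot|}\in\I_*(\Gamma)$. These functions have norm one and tend to $1$ as $r\to1$. Proposition \ref{closed} now provides finitely supported $m_n\to1$ with $\|m_n\|_*\le1$. For $*=\rS$ this is $\APS$. For $*=\rF$, the maps $T_{m_n}$ are finite rank complete contractions converging pointwise to the identity of $L_p(\LL\Gamma)$. The same symbols work for $p'$.
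\end{proof}

\begin{proof}[Proof of Theorems \ref{ThmA} and \ref{ThmB}]
Theorem \ref{ThmA} is the case $a_j=2^{-j}$, $b_j=1$ of Theorem \ref{ThmC}. In terms of $t=|1-\frac2p|$, a symmetric interval is $\{0\}$, or $[0,t_0]$ with $0<t_0<1$, or $[0,t_0)$ with $0<t_0\le1$. Associate to these cases the sequences
\[
2^{-j},\qquad j^{-1/t_0},\qquad\big(j\log^2(j+2)\big)^{-1/t_0}.
\]
Each is summable, and its $t$-th powers have infinite sum exactly for $t$ in the given set. Let $(a_j)$ be the sequence associated to $I$, and let $(b_j)$ be the maximum of the sequences associated to $I$ and $J$. Theorem \ref{ThmC} then gives Theorem \ref{ThmB}.
\end{proof}

\begin{remark}\label{RemNec}
We recall why the conditions on $I$ and $J$ are necessary. The set $\mathsf S(\Gamma)$ is a symmetric interval by duality and interpolation, and it contains $\mathsf F(\Gamma)$ by \eqref{App}. If $\Gamma$ is hyperlinear and $T$ is completely bounded on $L_p(\LL\Gamma)$, then $\id\otimes T$ has the same cb-norm on $L_p(\LL\Gamma\bar\otimes\LL\Gamma)$, see \cite[Section 1.1]{LS11}. Compressing it to the diagonal subgroup gives $\|m_T\|_\rF\le\|T\|_\cb$. A finite rank map can be perturbed to take values in $\CC[\Gamma]$, and then $m_T$ is finitely supported. So the CBAP is equivalent to $1\in\I_\rF(\Gamma)$, and $\mathsf F(\Gamma)$ is a symmetric interval too.
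\end{remark}

\section{Some open problems}

\subsection{Lattices and finite presentations}
Our groups are given by infinitely many relations, and the construction says nothing about algebraic groups. It does show that an equality $\mathsf F(\Gamma)=\mathsf S(\Gamma)$ for lattices cannot follow from finite generation, exactness and soficity alone.

\begin{problem}
Is $\mathsf F(\Gamma)=\mathsf S(\Gamma)$ for all lattices in simple algebraic groups over local fields? Is there a finitely presented or a linear group for which the two ranges differ?
\end{problem}

\subsection{The Banach approximation property}
The estimate \eqref{Cauchy} involves only ordinary multiplier norms. For the group in Theorem \ref{ThmA} it therefore excludes even uniformly bounded approximations of the identity by finitely supported Fourier multipliers. Complete boundedness enters when we pass from an arbitrary map $T$ to the symbol $m_T$.

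\begin{problem}
Can a group have $\APS$ while $L_p(\LL\Gamma)$ fails Grothendieck's approximation property?
\end{problem}

\end{document}
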